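\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qt}{\overline{\Q}_2}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\oX}{\overline{X}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Mp}{\operatorname{Mp}}
\newcommand{\CH}{\operatorname{CH}}
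\newcommand{\Griff}{\operatorname{Griff}}
\newcommand{\AJ}{\operatorname{AJ}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}

\title{Special cycles and Griffiths groups of infinite rank\\ on orthogonal Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Kudla's special cycles span a subspace of infinite dimension in the Griffiths group of an orthogonal Shimura variety of odd dimension $2n-1\geq3$ and sufficiently deep level, provided that the quadratic space splits at a place above 2.
This applies to Siegel modular threefolds.
The classes belong to cuspidal representations of $\GL_{2n}$ and are nonzero along families of quadratic twists.
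The proof restricts cycle classes modulo 2 to circles of real points, and combines this with the multiplicity formula for $\SO_{2n+1}$.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Shimura's correspondence \cite{shi} between modular forms of half-integral and integral weight can be realized by a theta lift, and Waldspurger \cite{wal} showed that this lift vanishes when the central $L$-value does.
When the sign of the functional equation is $-1$, Gross-Kohnen-Zagier \cite{gkz} found a geometric substitute, in which the Fourier coefficients record the positions of Heegner points.
In degree 2, Ibukiyama \cite{ibu} conjectured a correspondence of the same kind, and Ishimoto \cite{ish1} established it by comparing two multiplicity formulae.
The forms of integral weight in that theorem have odd weight.
Their spinor $L$-functions therefore have sign $-1$, and the theta lift cannot produce the correspondence.

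The expected substitute, in every degree $n$, is Kudla's arithmetic theta lift \cite{kud97,kud04}.
Its Fourier coefficients are special cycles of codimension $n$ on an orthogonal Shimura variety of dimension $2n-1$.
For $n=2$ they are Shimura curves on a Siegel threefold.
The relevant components of these cycles are homologically trivial.
The purpose of this paper is to show that they nevertheless span a space of infinite dimension, even modulo algebraic equivalence.

Let $F$ be a totally real field and $n\geq2$.
Let $V$ be a quadratic space over $F$ of signature $(2n-1,2)$ at one real place and positive definite at the others.
\emph{We assume throughout that $V$ is split at some place $v$ above 2.}
Let $X_K$ be the Shimura variety of $\SO(V)$ of level $K$.
Recall that the Griffiths group $\Griff^n$ is the group of homologically trivial cycles of codimension $n$ modulo algebraic equivalence.

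\begin{thm}\label{A}
For every sufficiently small $K$, the homologically trivial special cycles span a subspace of infinite dimension in $\Griff^n(X_{K,\overline{F}})\otimes\Q$.
The Griffiths group of any smooth projective compactification of $X_{K,\overline{F}}$ also has infinite rank.
\end{thm}

For example, the theorem applies to the moduli space of principally polarized abelian surfaces with full level $N$ structure, for every sufficiently divisible $N$.

The second theorem locates these classes in the automorphic spectrum.
If a cohomological representation $\pi$ of $\SO(V)$ transfers to a cuspidal representation $\tau$ of $\GL_{2n}(\A_F)$, it cuts out a Galois representation $M_\pi$ of dimension $2n$ in the middle cohomology.

\begin{thm}\label{B}
There are infinitely many such pairs $(\pi,\tau)$, no two of them quadratic twists of each other, with the following property.
For each prime $\fq$ in a set of positive upper density, there are a quadratic character $\eta_\fq$ of conductor $\fq$ and a special cycle with nonzero 2-adic Abel-Jacobi class in $H^1(F,M_\pi(n)\otimes\eta_\fq)$.
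\end{thm}

For $F=\Q$, the generating series of Kudla's cycles $Z(T,\phi)$ is modular by W.~Zhang \cite{zha} and Bruinier-Raum \cite{br}.
This brings us back to half-integral weight.

\begin{thm}\label{C}
Let $F=\Q$, and let $\tau$ and $\fq$ be as in Theorem \ref{B}.
There are a Schwartz function $\phi$ and a linear form $\ell$ on the Chow group, with the Hecke eigenvalues of $\tau\otimes\eta_\fq$ at almost all primes, such that
\[
\sum_{T\geq0}\ell(Z(T,\phi))\,e^{2\pi i\tr(Tz)}
\]
is a nonzero Siegel modular form of degree $n$ and weight $n+\frac12$.
\end{thm}

We now compare these theorems with earlier work.
Griffiths groups of infinite rank were found by Clemens \cite{cle} on quintic threefolds, by Schoen \cite{sch} on elliptic modular threefolds, and by Nori \cite{nor} on abelian threefolds.
Shnidman-Sweeting \cite{ss} recently treated cubes of elliptic curves; as they do, we separate classes by quadratic characters.
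The established approach to special cycles is a height formula, as in \cite{gkz,kry} for $n=1$.
In higher dimension, Li-Liu \cite{ll} and Disegni-Liu \cite{dl} obtain nonzero special cycles on unitary Shimura varieties when a complex or $p$-adic $L$-function has a simple central zero.
To prove Theorem \ref{B} in that way, one would need both an orthogonal height formula and simple zeros for quadratic twists of an $L$-function of degree $2n$.
Our proof uses neither.

In \S\ref{Main}, we define the cycles and state a more precise theorem.
In \S\ref{MF}, we give a condition at $v$ which forces $\tau$ to be cuspidal and prevents algebraically trivial cycles from contributing to $M_\pi$.
In \S\ref{Tor}, we show that a generic part of the cohomology modulo 2 lies in the middle degree.
This is Koshikawa's argument \cite{kos} for the theorem of Caraiani-Scholze \cite{cs}, adapted to our groups and to the prime 2; compare also Peng \cite{pen}.
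It reduces our problem to nonvanishing modulo 2.

The central computation is in \S\ref{Real}.
A suitable maximal torus gives circles of real points on $X_K$, along which the stabilizer is $\{\pm1\}^n$.
Restriction to these circles is Hecke equivariant, by the mechanism of Treumann-Venkatesh \cite{tv}.
We show that the restriction of a special cycle is an Euler class multiplied by an explicit Euler product.
This may be viewed as a higher dimensional relative of Birch's use of complex conjugation for Heegner points \cite{bir}.
In \S\ref{Proof}, we impose the condition at $v$ without changing the cycles modulo 2, in the spirit of the congruences of \cite{ep,fis}, and finish the proofs.

The level $K$ is not made explicit.
Also, the method produces representations in certain congruence classes modulo 2 and does not treat a prescribed one.
In particular it does not decide whether the cycles are nonzero for the level one forms of \cite{ish1}.
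Like that paper, ours depends on Arthur's classification \cite{art}.
We also use the preprints \cite{fs,kos,dhkz,pen}.

\begin{notation}
We write $\A_f$ for the finite adeles of $F$, and $\calO_w$, $\varpi_w$ for the ring of integers and a uniformizer at a finite place $w$.
Put $d=2n-1$ and $\oX_K=X_{K,\overline{F}}$.
The absolute Galois group of a field $L$ is $\Gal_L$.
We fix an isomorphism $\Qt\cong\C$.
Let $\calO$ be the ring of integers of a finite extension of $\Q_2$, enlarged whenever necessary, with uniformizer $\varpi$ and residue field $k$.
The irreducible representation of $\mathrm{SL}_2(\C)$ of dimension $a$ is $S_a$.
\end{notation}

\section{Main theorem}\label{Main}
\subsection{Review on orthogonal Shimura varieties}
Let $Q$ be the quadratic form of $V$ and $\iota$ the indefinite real place.
Put $G=\SO(V)$, and let $\nu$ be the spinor norm.
Let $D$ (resp.\ $D_0$) be the space of oriented (resp.\ unoriented) negative planes in $V_\iota$.
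For a compact open subgroup $K\subset G(\A_f)$, the canonical model $X_K$ over $F$ has dimension $d$, and
\[
X_K(\C)=G(F)\backslash D\times G(\A_f)/K.
\]
If $K$ is not neat, we regard $X_K$ as the quotient stack $[X_{K'}/(K/K')]$ for a neat normal subgroup $K'$.
It is proper when $F\neq\Q$.
By \cite{ms}, complex conjugation acts on $X_K(\C)$ by reversing the orientation of the plane.

The interior cohomology, that is, the image of $H^d_c$ in $H^d$, decomposes as
\[
H^d_!(\oX_K,\Qt)=\bigoplus_\pi M_\pi\otimes\pi^K.
\]
Here $\pi$ runs over the finite parts of discrete automorphic representations of $G$, and $M_\pi$ is a representation of $\Gal_F$.

\subsection{Special cycles}
Let $W\subset V$ be a totally positive subspace of dimension $n$.
Let $N_W\subset G$ be its stabilizer, and $H_W=\SO(W^\perp)\subset N_W$.
The planes orthogonal to $W$ form a submanifold $D_W\subset D$ of complex codimension $n$.

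\begin{defn}
For a finitely supported function $f$ on $N_W(F)\backslash G(\A_f)/K$, let $Z(W,f)$ be the algebraic cycle on $\oX_K$ whose pullback to $D\times G(\A_f)/K$ is
\[
\sum_{g\in G(\A_f)/K}\ \sum_{\gamma\in G(F)/N_W(F)}f(\gamma^{-1}g)\,D_{\gamma W}\times\{g\}.
\]
A special cycle is a linear combination of such cycles.
\end{defn}

This construction is compatible with pullback in $K$ and with the action of $G(\A_f)$.
Let $\eta$ be a quadratic idele class character which is trivial at the real places.
The reciprocity law for the connected components of the Shimura variety of $H_W$ gives
\begin{equation}\label{rec}
f(hg)=\eta(\nu(h))f(g)\ \ (h\in H_W(\A_f))
\quad\Longrightarrow\quad
\sigma Z(W,f)=\eta(\sigma)Z(W,f)\ \ (\sigma\in\Gal_F).
\end{equation}
The cycles for which $f$ is left $H_W(\A_f)$-invariant lie in the span of Kudla's weighted cycles $Z(T,\phi)$ with $T>0$ \cite[\S5]{kud97}.

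If $\Omega$ is a $K$-stable compact open subset of the orbit $G(\A_f)W$, we write $Z(W,\Omega)$ for the cycle attached to $f(g)=1_\Omega(g^{-1}W)$.
It is defined over $F$.

\subsection{Statement}
\begin{thm}\label{main}
There are a set $\calQ$ of primes of $F$ of positive density and quadratic characters $\eta_\fq$ of conductor $\fq\in\calQ$ with the following property.
Put $\eta_I=\prod_{\fq\in I}\eta_\fq$ for each finite subset $I\subset\calQ$.
For every integer $m\geq2$, there are a neat level $K'$, a finite set $\Pi$ of representations $\pi$, and homologically trivial special cycles $Y_I$ on $\oX_{K'}$ with coefficients in $\Qt$, such that:
\begin{enumerate}[(1)]
\item each $\pi\in\Pi$ transfers to a cuspidal representation $\tau$ of $\GL_{2n}(\A_F)$, and the parameter of $\tau_v$ is $\varphi\oplus\varphi^\vee$, where $\varphi$ is irreducible and $\det\varphi$ has order greater than $m$ on inertia;
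\item $\Gal_F$ acts on $Y_I$ by $\eta_I$, and for each $I$ there is $\pi\in\Pi$ such that the Abel-Jacobi class of $Y_I$ has a nonzero component in $H^1(F,M_\pi(n)\otimes\eta_I)\otimes\pi^{K'}$;
\item the cycles $Y_I$ are linearly independent modulo algebraic equivalence.
\end{enumerate}
\end{thm}

The proof will show that $M_\pi\otimes\pi^{K'}$ is a direct summand of $H^d(\oX_{K'},\Qt)$ for $\pi\in\Pi$, so that (2) makes sense.
Note that $K'$ does not depend on $I$.
Thus there are at least $2^r$ independent classes over the extension of degree $2^r$ cut out by any $r$ of the characters $\eta_\fq$.

\section{Multiplicity formula and the interior cohomology}\label{MF}
\subsection{Parameters and Galois representations}
We use the following three results.
\begin{itemize}
\item (\cite{art,ish2}.)
Every discrete automorphic representation of $G$ has an elliptic $A$-parameter $\psi=\bigoplus_i\tau_i\boxtimes S_{d_i}$ of dimension $2n$, with $\tau_i$ self-dual and cuspidal, which describes almost all of its local components.
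If $\psi=\tau\boxtimes S_1$, then the $\psi$-part of the discrete spectrum is the sum, with multiplicity one, of all members of the product of the local $L$-packets of $G$ attached to $\tau$.
\item (\cite{blggt} and the references there.)
If such a $\tau$ has the infinitesimal character of the trivial representation, it has a semisimple 2-adic Galois representation $\rho_\tau$ with a perfect pairing to $\Qt(-d)$.
Its Hodge-Tate weights are $0,\ldots,d$.
It is compatible with $\tau_w$ up to semisimplification at every finite place $w$, including those above 2.
\item (Eichler-Shimura relation, \cite{dhkz}.)
Let $p$ be an odd prime at which $K$ is hyperspecial, and let $\fp\mid p$ have degree one.
On the cohomology of $\oX_K$ with coefficients in $k$, $\calO$ or $\Qt$, the Frobenius at $\fp$ is a root of
\begin{equation}\label{ES}
\prod_{i=1}^{2n}(x-p^{d/2}\alpha_i).
\end{equation}
Here $\alpha_1,\ldots,\alpha_{2n}$ are the eigenvalues of the Satake parameter in $\mathrm{Sp}_{2n}$, and symmetric polynomials in them are viewed as Hecke operators at $\fp$.
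The coefficient prime 2 is allowed, since $G$ has trivial center.
\end{itemize}

\subsection{A local condition}
The split group $G(F_v)$ has a Siegel parabolic subgroup with Levi factor $\GL_n(F_v)$.

\begin{defn}
Let $m\geq2$.
An irreducible representation of $G(F_v)$ is $m$-good if it is a subquotient of the representation induced from a supercuspidal representation $\sigma$ of $\GL_n(F_v)$ whose central character has order greater than $m$ on $\calO_v^\times$.
\end{defn}

For such $\sigma$, the contragredient is not an unramified twist of $\sigma$.

\begin{prop}\label{good}
Suppose that $M_\pi\neq0$ and that $\pi_v$ is $m$-good.
Then $\pi$ satisfies Theorem \ref{main} (1), and $\dim M_\pi=2n$.
Moreover, no nonzero $\Gal_F$-stable subspace of $M_\pi$ has all its Hodge-Tate weights in $\{n-1,n\}$.
\end{prop}

\begin{proof}
Let $\varphi$ be the parameter of $\sigma$ and $\psi$ the $A$-parameter of $\pi$.
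We first show that
\begin{equation}\label{inf}
\text{the semisimple parameter of the Weil group attached to $\psi_v$ is $\varphi\oplus\varphi^\vee$.}
\end{equation}
We use the device of Gan-Ichino \cite{gi}.
Take the abstract theta lift of our automorphic representation to $\Mp_{2r}$, and then to the split group $\SO_{2r'+1}$, where $r'\gg r\gg n$.
By J.-S.~Li \cite{li}, these stable range lifts again occur in the discrete spectrum.
The unramified correspondence shows that the parameter of the second lift is the sum of a quadratic twist of $\psi$ and two terms of the form (character)$\,\boxtimes S_a$.
By Kudla \cite{kud86}, its cuspidal support at $v$ contains the same twist of $\sigma$ or $\sigma^\vee$.
The extended cuspidal support of a member of a local $A$-packet is the one given by its parameter \cite{moe}.
Since $\varphi$ and $\varphi^\vee$ are distinct and are not characters, both occur in $\psi_v$.
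This proves \eqref{inf}.

Each summand $\tau_i\boxtimes S_{d_i}$ is self-dual, so its localization contains both $\varphi$ and $\varphi^\vee$.
Hence there is only one summand.
Its $d_i$ is 1, since $\varphi^\vee$ is not an unramified twist of $\varphi$.
Thus $\psi=\tau\boxtimes S_1$, and Theorem \ref{main} (1) holds.

The packet of $\tau$ at $\iota$ is the discrete series packet with trivial coefficients.
By the multiplicity formula each member occurs once, and it is cuspidal because it is tempered at infinity.
So $M_\pi$ has dimension $2n$, with Hodge-Tate weights $0,\ldots,d$ at the embedding determined by $\iota$.

Let $\calG$ be the Zariski closure of the image of $\Gal_F$ on $M_\pi^{\mathrm{ss}}\oplus\rho_\tau$.
By \eqref{ES} and the Chebotarev theorem, every weight of a maximal torus of $\calG^\circ$ on $M_\pi^{\mathrm{ss}}$ is a weight on $\rho_\tau$.
Both have $2n$ distinct weights, as the Hodge-Tate cocharacter shows.
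Hence they are isomorphic and multiplicity free as representations of $\calG^\circ$.

Suppose that $M'\subset M_\pi$ is a nonzero stable subspace with weights in $\{n-1,n\}$.
The unique $\calG^\circ$-subrepresentation $\rho'\subset\rho_\tau$ isomorphic to $(M')^{\mathrm{ss}}$ is then stable under $\calG$, and it has the same weights.
In particular $\dim\rho'\leq2$.
By \eqref{inf}, we must have $n=2$, and $\rho'$ corresponds at $v$ to $\varphi$ or $\varphi^\vee$.
Thus $\rho'$ is irreducible and not isomorphic to $\rho'^\vee(-d)$, so it is isotropic.
It follows that $\rho_\tau/\rho'\cong\rho'^\vee(-d)$ also has weights $n-1,n$.
This is a contradiction.
\end{proof}

\begin{cor}\label{alg}
Let $\pi$ be as in Proposition \ref{good}, and let $e:H^d(\oX_K,\Qt)\to M_\pi$ be $\Gal_F$-equivariant.
Then $e$ kills the Abel-Jacobi class of every algebraically trivial cycle.
\end{cor}

\begin{proof}
Such a cycle is a combination of images of divisors of degree zero on smooth projective curves $C$ over $\overline F$ under correspondences.
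Over a finite extension of $F$, its class comes from the images of the corresponding maps $H^1(C,\Qt)(1-n)\to H^d(\oX_K,\Qt)$.
The sum of the images of all such maps is $\Gal_F$-stable, with Hodge-Tate weights in $\{n-1,n\}$.
So $e$ is zero on it.
\end{proof}

\section{The generic part of the cohomology modulo 2}\label{Tor}
Fix a compact open subgroup $K^v=\prod_{w\neq v}K_w$.
Let $p$ be an odd prime which splits completely in $F$, such that $K_w$ is hyperspecial for all $w\mid p$.
Fix $\fp\mid p$, and assume that $\sqrt p\in\calO$.
Note that $\sqrt p\equiv1\pmod\varpi$.
Define a Hecke operator at $\fp$ by
\[
t=\prod_{i\neq j}\bigl(\alpha_i^{(2n)!}-\alpha_j^{(2n)!}\bigr).
\]
We call a Satake parameter over $\overline k$ \emph{generic} if $t$ does not vanish at it.
Its eigenvalues are then distinct, and hence different from 1.
For cohomology with finite coefficients, a subscript $t$ denotes the localization which inverts $t$.
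For $\calO$-coefficients we take the inverse limit of these localizations.

\subsection{The local case}
For a Newton stratum $b$ at $\fp$, let $J_b$ be the factor at $\fp$ of the associated group.
If $b$ is not ordinary, then $J_b$ is either $D_h^\times\times\SO_{2n+1-2h}$, with $D_h$ a division algebra of degree $h\geq2$, or the nonsplit form of $\SO_{2n+1}$.

\begin{lem}\label{local}
If $b$ is not ordinary, no irreducible smooth $\overline k$-representation of $J_b$ has a Fargues-Scholze parameter \cite{fs} which is unramified and generic.
\end{lem}

\begin{proof}
A Hecke algebra of $J_b$ of pro-$p$ level over $\calO$ is flat over $\calO$.
By \cite{dhkm}, it is finite over the image of the excursion algebra, which is a finitely generated $\calO$-algebra.
Every $\overline k$-point of this image therefore lifts to an integral point in characteristic 0.
So the parameter of an irreducible $\overline k$-representation is the reduction of that of an irreducible $\Qt$-representation.

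By \cite{hkw} for $D_h^\times$ and \cite{pen} for odd orthogonal groups, the latter is the semisimplification of the usual $L$-parameter.
As a representation of dimension $2n$, this $L$-parameter has an irreducible summand $\varphi_1\boxtimes S_a$ of dimension at least 2, because it is relevant for $J_b$.
The twists by powers of $\sqrt p$ in the embedding of dual groups disappear modulo $\varpi$.

Suppose that the reduction is unramified.
If $a\geq2$, two Frobenius eigenvalues are congruent.
If $f=\dim\varphi_1\geq2$, then inertia acts on $\varphi_1$ through a 2-group.
Thus $\varphi_1$ is tame, and is induced from the unramified extension of degree $f$.
Its Frobenius eigenvalues have the same $f$-th power.
In both cases $t$ vanishes modulo $\varpi$.
\end{proof}

\subsection{The global case}
Let $X^{\mathrm{ord}}$ be the ordinary locus in the geometric special fiber at $\fp$.
The Igusa stacks of \cite{dhkz} give Mantovan's filtration, in the form of \cite[\S7]{kos}.
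This is a finite Hecke equivariant filtration on $R\Gamma(\oX_K,\overline k)$, indexed by the Newton strata.
The quotient for the ordinary stratum is given by restriction to $R\Gamma(X^{\mathrm{ord}},\overline k)$.
The piece for $b$ is, up to shift and twist, a derived tensor product of the cohomology of an Igusa variety with $R\Gamma_c(\mathcal M_b,\overline k)$, where $\mathcal M_b$ is the local Shimura variety of hyperspecial level.

\begin{prop}\label{van}
There is an integer $N\geq1$, depending only on $K^v$, such that the following holds if $p\equiv1\pmod N$.
For every neat $K=K_vK^v$,
\begin{enumerate}[(1)]
\item $H^i_c(\oX_K,k)_t\cong H^i(\oX_K,k)_t$, and this is zero for $i\neq d$;
\item $H^d(\oX_K,k)_t$ has no nonzero $\Gal_L$-invariants if $[L:F]\leq2$.
\end{enumerate}
\end{prop}

\begin{proof}
We begin with the boundary, which is present only when $F=\Q$.
A proper rational Levi subgroup has a factor $\GL_a$ with $a\leq2$.
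Any eigensystem at $p$ in the $k$-cohomology of a Borel-Serre stratum comes, through the Satake map, from the cohomology of the Levi subgroup, at a level which is bounded away from 2 (see \cite[\S3]{nt}).
Its central character on $\GL_a$ is a Dirichlet character with values in $\overline k^\times$.
This character has odd order, so its conductor divides an odd integer $N$ depending only on $K^v$.
If $p\equiv1\pmod N$, the product of the $a$ corresponding Satake eigenvalues is 1.
One of them then coincides with one of their inverses, so the parameter is not generic.
This proves the isomorphism in (1).

Let $\mathfrak m$ be a generic maximal ideal of the Hecke algebra at $\fp$.
Excursion operators commute with the geometric Hecke operators.
As in \cite[\S4]{kos}, every irreducible $J_b$-subquotient of $H^*_c(\mathcal M_b,\overline k)_{\mathfrak m}$ therefore has the parameter given by $\mathfrak m$.
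By Lemma \ref{local}, only the ordinary piece of the filtration survives localization.
Hence
\[
H^i_c(\oX_K,k)_t\cong H^i(\oX_K,k)_t\longrightarrow H^i(X^{\mathrm{ord}},k)
\]
is injective.

We may compute this map on the special fiber \cite{ls}.
Let $j$ embed $X^{\mathrm{ord}}$ in the ordinary locus $X^{*,\mathrm{ord}}$ of the minimal compactification; it is the identity if $F\neq\Q$.
The map factors through $H^i(X^{*,\mathrm{ord}},j_!k)$.
The variety $X^{*,\mathrm{ord}}$ is affine, by the Hasse invariant on a cover of Hodge type \cite{kw}.
Artin's vanishing theorem now gives (1) for $i>d$.
Since $t$ is self-adjoint, Poincar\'e duality gives it for $i<d$.

By \eqref{ES}, no eigenvalue of Frobenius at $\fp$ on $H^d(\oX_K,k)_t$ is 1.
In characteristic 2 the same holds for its square.
This proves (2).
\end{proof}

Assume from now on that $p\equiv1\pmod N$.
Then $\sH_K=H^d(\oX_K,\calO)_t$ is a free $\calO$-module.
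It is a direct summand of $H^d(\oX_K,\calO)$, it lies in the interior cohomology, and its reduction is $H^d(\oX_K,k)_t$.
The cycle class and the Hochschild-Serre spectral sequence give a map
\[
\AJ_t:\CH^n(X_{K,L})\otimes\calO\longrightarrow H^1(L,\sH_K(n)).
\]
On homologically trivial cycles it is the Abel-Jacobi map followed by the projection to $\sH_K$.

\begin{cor}\label{crit}
Let $K=K_vK^v$ be arbitrary, let $K'=K_v'K^v$ be a neat normal subgroup of $K$, and let $[L:F]\leq2$.
Let $Z$ be a cycle on $X_K$ whose class in $H^{2n}(X_{K,L},k)_t$ is nonzero.
If a cycle $Y$ on $X_{K',L}$ with coefficients in $\calO$ is congruent modulo $\varpi$ to the pullback of $Z$, then $\AJ_t(Y)$ is not torsion.
\end{cor}

\begin{proof}
By Proposition \ref{van}, $H^i(X_{K',L},k)_t=0$ for $i<2n$, and
\[
H^{2n}(X_{K',L},k)_t=H^1(L,\sH_{K'}/\varpi).
\]
The spectral sequence for the group $K/K'$ then shows that pullback from $H^{2n}(X_{K,L},k)_t$ is injective.
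Hence $\AJ_t(Y)\neq0$.
The group $H^1(L,\sH_{K'}(n))$ is torsion free by Proposition \ref{van} (2).
\end{proof}

\section{Real points and a maximal torus}\label{Real}
\subsection{The torus and the level}
Choose an orthogonal basis $e_0,x_1,x_1',\ldots,x_n,x_n'$ of $V$, and put
\[
P_i=\langle x_i,x_i'\rangle,\qquad W=\langle x_1,\ldots,x_n\rangle.
\]
We require the following conditions.
\begin{enumerate}[(a)]
\item At $\iota$, the two negative basis vectors are $e_0$ and $x_n'$.
\item Each $P_i$ is anisotropic over $F$.
\item Each $P_i$ is split over $F_v$, and $W\otimes F_v$ has a self-adjoint endomorphism $B$ with irreducible characteristic polynomial and nonzero trace.
\end{enumerate}
To arrange (c) locally, diagonalize the trace form of a field of degree $n$ over $F_v$ as $\langle b_1,\ldots,b_n\rangle$.
Write the $i$-th hyperbolic plane of $V_v$ as $\langle b_i,-b_i\rangle$, and let $B$ be multiplication by a suitable generator of the field.
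Condition (b) is automatic for $i<n$, and for $i=n$ it can be imposed at one more place.
All conditions are open, so weak approximation and orthogonalization give a global basis.

Put
\[
A=\prod_{i=1}^n\SO(P_i),\qquad \Delta=\{\pm1\}^n\subset A(F).
\]
Let $F_i$ be the quadratic field which splits $P_i$.
Choose distinct primes $r_i$, larger than $(2n)!$ and $[F:\Q]!$, and characters
\[
\chi_i:\SO(P_i)(F)\backslash\SO(P_i)(\A_f)\longrightarrow k^\times
\]
of order $r_i$.
Such characters exist for large $r_i$.
Indeed the units of $\SO(P_i)$ have rank at most one, so it suffices to allow ramification at two split primes whose norms are 1 modulo $r_i$.
Put $\chi=\prod_i\chi_i$.

Let $S$ be a finite set of finite places which contains those above 2 and generates the class group.
We take it so large that $\chi$ is unramified, and the basis vectors have unit norms, outside $S$.
For $w\notin S$, let $\mathcal L_w$ be the lattice spanned by the basis, and put $K_w=\SO(\mathcal L_w)$ and $A_w^\circ=A(F_w)\cap K_w$.
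For $w\in S$, choose a compact open subgroup $A_w^\circ\subset\ker\chi_w$ which is the product of $\Delta$ and a torsion free group.
Put $A^\circ=\prod_wA_w^\circ$.
By (a), (b) and the unit theorem,
\begin{equation}\label{Lam}
\Lambda:=A(F)\cap A^\circ\cong\Delta\times\Z.
\end{equation}

\begin{defn}
Let $w\in S$.
A compact open subset $\Omega_w\subset G(F_w)W$ is adapted if it is stable under $A_w^\circ$ and its set of $\Delta$-fixed points is $A_w^\circ W$.
A level for $\Omega_w$ is a compact open subgroup $K_w$ which stabilizes $\Omega_w$ and satisfies $K_w\cap A(F_w)=A_w^\circ$.
\end{defn}

A $\Delta$-stable subspace near $W$ is a sum of lines, one in each $P_i$.
Thus $A_w^\circ W$ is open in the set of $\Delta$-fixed points, and adapted sets exist.
Every adapted set has a level: take the product of $A_w^\circ$ with a small open subgroup which it normalizes.
We fix $\Omega_w$ and $K_w$ for $w\in S\setminus\{v\}$.
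This determines $K^v$, and hence the integer $N$ of Proposition \ref{van}.
In the rest of this section, $\Omega_v$ is any adapted set, $K_v$ is a level for it, and $K=K_vK^v$.
Since $K$ contains $\Delta$, it is not neat.

\subsection{Auxiliary primes}
Let $F_S$ be the compositum of the quadratic extensions of $F$ which are unramified at the finite places outside $S$.
It contains $\sqrt{-1}$ and all $F_i$.
If $\fq\notin S$ splits in $F_S$, then $\SO(P_i)(F_\fq)\cong F_\fq^\times$.
Let $\chi_i(\fq)$ be the value of $\chi_i$ at a uniformizer; it is well defined up to inversion.
Put
\[
\calQ=\{\fq\notin S\mid \fq\text{ splits completely in }F_S,\ \chi_i(\fq)\neq1\text{ for all }i\}.
\]
The character $\chi_i$ cuts out a cyclic extension of $F_i$ of degree $r_i$ which is dihedral over $F$.
This extension is not contained in $\widetilde F_S(\mu_N)$, where $\widetilde F_S$ is the Galois closure of $F_S$ over $\Q$.
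Indeed, $[\widetilde F_S:\Q]$ is prime to $r_i$, and $\Gal(\widetilde F_S(\mu_N)/\widetilde F_S)$ is central.
By the Chebotarev theorem, $\calQ$ has positive density and contains a prime $\fp$ satisfying all the conditions of \S\ref{Tor}.
We fix such a $\fp$ and the corresponding operator $t$.
The parameter $\{\chi_i(\fp)^{\pm1}\}$ is generic by the choice of the $r_i$.

By class field theory, each $\fq\in\calQ$ admits a totally positive element $a_\fq\in F^\times$ which is a square at the places of $S$ and has odd valuation exactly at $\fq$.
It is unique modulo squares, since $S$ generates the class group.
Let $\eta_\fq$ be the character of $F(\sqrt{a_\fq})$.
It has conductor $\fq$, and it is trivial at $S$ and at the real places.

For a finite set $I\subset\calQ$, put $a_I=\prod_{\fq\in I}a_\fq$.
The plane $P_i$ represents $a_IQ(x_i)$ at every place, so there is $y_i\in P_i$ with $Q(y_i)=a_IQ(x_i)$.
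Put
\[
W_I=\langle y_1,\ldots,y_n\rangle.
\]
For $w\in S$ we have $W_I\in A(F_w)W$.
For $w\notin S$, let $\epsilon_w$ be 1 if $w\in I$ and 0 otherwise, and put
\[
\Omega_w=\{W'\in G(F_w)W_I\mid \varpi_w^{-\epsilon_w}Q\text{ is unimodular on }W'\cap\mathcal L_w\}.
\]
This is a single $K_w$-orbit, by Witt's theorem for primitive sublattices of $\mathcal L_w$.
Finally, put $\Omega_I=\prod_w\Omega_w$ and $Z_I=Z(W_I,\Omega_I)$.
All the cycles $Z_I$ live on the same stack $X_K$.

\subsection{A Hecke equivariant functional}
Let $L/F$ be a finite extension with a real place above $\iota$.
Comparison with equivariant singular cohomology gives a map
\[
H^*(X_{K,L},k)\longrightarrow H^*_{\Gal(\C/\mathbb R)}(X_K(\C),k)=H^*_{G(F)}(D_0\times G(\A_f)/K,k).
\]
It commutes with Hecke operators and carries cycle classes to equivariant fundamental classes.

Let $\fl\subset D_0$ be the geodesic formed by the planes $\langle e_0,y\rangle$, where $y\in P_n\otimes_\iota\mathbb R$ is negative.
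The group $\Delta$ fixes $\fl$ pointwise, and $\Lambda/\Delta$ acts on it by translations.
For $a\in A(\A_f)$, restriction to $\fl\times\{aK\}$ gives
\[
\res_a:H^*(X_{K,L},k)\longrightarrow H^*_\Lambda(\fl,k)=H^*(\Lambda,k)=k[u_1,\ldots,u_n][\omega]/(\omega^2).
\]
Here $u_i$ is the $i$-th coordinate character of $\Delta$, extended by \eqref{Lam}, and $\omega$ generates $H^1(\Lambda/\Delta,\mathbb F_2)$.
Define
\[
\lambda=\sum_{a\in A(F)\backslash A(\A_f)/A^\circ}\chi(a)\res_a.
\]

We shall use the following observation twice.
Suppose that a subgroup $\Lambda'\subset\Lambda$ does not contain $\Delta$.
Then $\Lambda'\Delta=\Lambda'\times\Delta'$ for a nontrivial subgroup $\Delta'\subset\Delta$.
On any space or pair of spaces where $\Delta$ acts trivially, restriction from $\Lambda'\Delta$ to $\Lambda'$ is surjective in equivariant cohomology.
Its composite with the transfer is multiplication by $|\Delta'|$.
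Therefore
\begin{equation}\label{transfer}
\text{the transfer from $\Lambda'$ to $\Lambda'\Delta$ is zero with coefficients in $k$.}
\end{equation}

\begin{lem}\label{hecke}
The map $\lambda$ is an eigenvector for the Hecke algebra at $\fp$, with Satake parameter $\{\chi_i(\fp)^{\pm1}\}$.
In particular, it factors through $H^*(X_{K,L},k)_t$.
\end{lem}

\begin{proof}
Let $T$ be a Hecke operator, viewed as a function on $G(F_\fp)/K_\fp$.
The double coset formula expresses $\res_a\circ T$ as a sum of transfers, one for each $\Lambda$-orbit in the support of $T$.
By \eqref{transfer}, only the $\Delta$-fixed cosets contribute.

Since $\fp$ is odd, a $\Delta$-stable unimodular lattice is the sum of its intersections with $\langle e_0\rangle$ and the $P_i$.
Thus the fixed cosets are the $bK_\fp$ with $b\in A(F_\fp)$, and these are fixed by $\Lambda$.
We obtain
\[
\res_a\circ T=\sum_{b\in A(F_\fp)/A_\fp^\circ}T(b)\res_{ab},
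\qquad
\lambda\circ T=\Bigl(\sum_bT(b)\chi(b)^{-1}\Bigr)\lambda.
\]
Let $U'$ be the unipotent radical of a Borel subgroup containing $A$ over $F_\fp$.
Modulo $\varpi$, the Satake transform of $T$ is $b\mapsto\sum_uT(bu)$, with $u\in U'(F_\fp)/U'(\calO_\fp)$.
The 2-group $\Delta$ acts on these cosets by conjugation, preserves the summand, and fixes only the trivial coset.
So the sum is $T(b)$, as required.
\end{proof}

\subsection{The restriction of a special cycle}
\begin{prop}\label{key}
For every finite $I\subset\calQ$, there is $c\in k^\times$ such that
\[
\lambda(\cl Z_I)=c\prod_{\fq\in I}\prod_{i=1}^n(1+\chi_i(\fq))\cdot\omega\prod_{i=1}^nu_i\prod_{i=1}^{n-1}(u_i+u_n).
\]
In particular, the class of $Z_I$ in $H^{2n}(X_{K,L},k)_t$ is nonzero.
\end{prop}

\begin{proof}
On $D_0\times\{aK\}$, the cycle is the locally finite sum of the branches $D_{W'}$ with $W'\in G(F)W_I$ and $a^{-1}W'\in\Omega_I$.
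Only finitely many $\Lambda$-orbits of branches meet $\fl$, since $\Lambda\backslash\fl$ is compact.
An orbit contributes the transfer of the restricted Thom class of one branch from the stabilizer of that branch.
By \eqref{transfer}, the contribution is zero unless $W'$ is $\Delta$-stable.

Let $W'$ be $\Delta$-stable.
As $\Omega_v$ is adapted, $W'=\bigoplus_iL_i$ with lines $L_i\subset P_i$.
The branch meets $\fl$ in exactly one point $z=\langle e_0,y\rangle$, where $y\perp L_n$, and its stabilizer in $\Lambda$ is $\Delta$.
The normal space at $z$ is $\operatorname{Hom}(z,W'_\iota)$.
The characters of $\Delta$ on it are
\[
u_i\ \text{ on }\operatorname{Hom}(\langle e_0\rangle,L_i),
\qquad
u_i+u_n\ \text{ on }\operatorname{Hom}(\langle y\rangle,L_i).
\]
Exactly one of these is trivial, and the corresponding line is tangent to $\fl$.
The Thom class therefore restricts to the class of the point $z\in\fl$ times the Euler class of the remaining $2n-1$ lines.
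So each such orbit contributes
\[
\omega\prod_{i=1}^nu_i\prod_{i=1}^{n-1}(u_i+u_n)\neq0.
\]

It remains to count these orbits with the weights $\chi(a)$.
The condition $a^{-1}W'\in\Omega_I$ implies that the square class $Q(L_i)/Q(y_i)$ is trivial at $S$ and has even valuation elsewhere.
It is also totally positive, so it is trivial by the choice of $S$.
By Witt's theorem, $W'\in A(F)W_I$.
The stabilizer of $W_I$ in $A(F)$ is $\Delta\subset A^\circ$.
Hence the weighted count unfolds to
\[
\sum_{a\in A(\A_f)/A^\circ}\chi(a)1_{\Omega_I}(a^{-1}W_I)
=\prod_w\ \sum_{a\in A(F_w)/A_w^\circ}\chi_w(a)1_{\Omega_w}(a^{-1}W_I).
\]

For $w\in S$, the local sum has exactly one nonzero term, because $\Omega_w$ is adapted.
For $w\notin S$, it factors over $i$.
The $i$-th condition says that a primitive vector on the line $a^{-1}F_wy_i$ has norm of valuation $\epsilon_w$.
If $P_i$ is not split at $w$, then $\epsilon_w=0$, the torus is compact, and the factor is 1.

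If $P_i$ is split, identify $P_i\cap\mathcal L_w$ with $\calO_w^2$ and the form $(s,s')\mapsto ss'$.
A primitive vector on the line through $(1,s)$ has norm of valuation $|\ord s|$.
As $a$ varies modulo units, $\ord s$ takes each value congruent to $\epsilon_w$ modulo 2 exactly once.
There is thus one term if $w\notin I$.
If $w\in I$, there are two terms, with ratio $\chi_i(w)^{\pm1}$.

This proves the formula.
Its right hand side is nonzero, because $\chi_i(\fq)\neq1$ and $k$ has characteristic 2.
The last assertion follows from Lemma \ref{hecke}.
\end{proof}

\section{Twisted cycles}\label{Proof}
We now modify $Z_I$ in two ways, neither of which changes it modulo $\varpi$.
The first gives it the Galois character $\eta_I$, and the second imposes the condition at $v$.

\subsection{The sign}
\begin{lem}\label{spin}
Let $w\notin S$ and $W'\in\Omega_w$.
Then $\eta_{I,w}\circ\nu$ is trivial on the stabilizer of $W'$ in $K_w$.
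\end{lem}

\begin{proof}
The spinor norm takes unit values on $K_w$ and is compatible with reduction.
This settles the case $w\notin I$.
Let $w\in I$.
The reduction of $W'\cap\mathcal L_w$ is a maximal isotropic subspace.
The spinor norm of an element stabilizing it is, modulo squares, the determinant on this subspace.
For an element stabilizing $W'$, that determinant is $\pm1$, since the element is an isometry of $W'$.
Finally, $-1$ is a square at $w$.
\end{proof}

For $w\notin S$, choose $g_w^0$ with $(g_w^0)^{-1}W_I\in\Omega_w$, taking $g_w^0=1$ for almost all $w$.
Any $g\in G(F_w)$ with $g^{-1}W_I\in\Omega_w$ lies in $hg_w^0K_w$ for some $h\in N_{W_I}(F_w)$.
Put $s_w(g)=\eta_{I,w}(\nu(h))$, and put $s_w(g)=0$ for all other $g$.
This is well defined by Lemma \ref{spin}.

For $\xi\in C_c^\infty(G(F_v)W,\calO)$, define
\[
Y_I(\xi)=Z(W_I,f),\qquad
f(g)=\xi(g_v^{-1}W_I)\prod_{w\in S\setminus\{v\}}1_{\Omega_w}(g_w^{-1}W_I)\prod_{w\notin S}s_w(g_w).
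\]
Since $\eta_I$ is trivial at $S$ and at infinity, we have
\begin{equation}\label{equiv}
f(hg)=\eta_I(\nu(h))f(g),\qquad h\in N_{W_I}(\A_f),
\end{equation}
and $f$ is left $N_{W_I}(F)$-invariant.
By \eqref{rec}, $\Gal_F$ acts on $Y_I(\xi)$ by $\eta_I$.
The map $\xi\mapsto Y_I(\xi)$ is $G(F_v)$-equivariant.
If $\xi\equiv1_{\Omega_v}\pmod\varpi$, then $Y_I(\xi)$ is congruent to the pullback of $Z_I$.

\subsection{The test function at $v$}
Put $\sH=\varinjlim_{K_v}\sH_{K_vK^v}\otimes\Qt$.
This is an admissible semisimple representation of $G(F_v)$.
Fix $m\geq2$, and write $\sH=\sH^+\oplus\sH^-$, where $\sH^+$ is the sum of the $m$-good isotypic components and $\sH^-$ is the sum of the others.

\begin{prop}\label{test}
There are an adapted set $\Omega_v$ and a function $\xi\equiv1_{\Omega_v}\pmod\varpi$ such that the $\sH^-$-component of $\AJ_t(Y_I(\xi))$ is zero for every $I$.
\end{prop}

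\begin{proof}
Using (c), write $V_v=R\oplus F_ve_0\oplus R'$, where each of $R$ and $R'$ is a sum of isotropic lines, one from each $P_i$.
The stabilizer of $R$ is a Siegel parabolic subgroup $U\rtimes\GL(R)$, and $A(F_v)\subset\GL(R)$.
We transport $Q|_W$ and $B$ to $R$ by the projection $W\otimes F_v\cong R$.

The reflection in $W$ interchanges $R$ and $R'$.
So the stabilizer of $W$ in the parabolic subgroup is the orthogonal group $\mathrm O(R)\subset\GL(R)$.
Counting dimensions, we see that
\begin{equation}\label{open}
U\times\GL(R)/\mathrm O(R)\longrightarrow G(F_v)W,\qquad(u,g)\mapsto ugW,
\end{equation}
is an open embedding.

Let $R_0\subset R$ be a lattice stable under $A_v^\circ$, and put $J_j=1+\varpi_v^j\End(R_0)$.
For large $j_0$, the set of $\Delta$-fixed points of $\Xi=A_v^\circ J_{j_0}W$ is $A_v^\circ W$.
The centralizer of $\Delta$ in $U$ is trivial.
By \eqref{open}, it follows that $U_1\Xi$ is adapted for \emph{every} compact open subgroup $U_1\subset U$ normalized by $\GL(R_0)$.

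Let $\psi_v$ be an additive character of $F_v$ with conductor $\calO_v$, and put
\[
\theta(1+x)=\psi_v\bigl(\varpi_v^{c_0-2j}\tr(Bx)\bigr),\qquad 1+x\in J_j.
\]
If $1+x$ is orthogonal, then $2\tr(Bx)=-\tr(Bxx^*)$, because $B$ is self-adjoint.
Hence there is $c_0$, independent of $j$, for which $\theta$ is a character of $J_j$ that is trivial on $J_j\cap\mathrm O(R)$.
Its values are roots of unity of 2-power order, so they are congruent to 1 modulo $\varpi$.

We claim that, for large $j$, any irreducible representation of $\GL(R)$ containing $\theta^{\pm1}$ is supercuspidal, with central character of order greater than $m$ on $\calO_v^\times$.
The second assertion follows from $\tr B\neq0$.
If the representation is not supercuspidal, it embeds in a properly induced one.
By the Iwasawa decomposition, $\theta$ is then trivial on the intersection of $J_j$ with the unipotent radical of a proper parabolic subgroup.
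So $B$ lies in a proper parabolic subalgebra modulo $\varpi_v^{j-c_0}\End(R_0)$.
This is impossible for large $j$, since irreducibility of the characteristic polynomial is an open condition.
We fix such a $j\geq j_0$.

Write $\Xi=\bigsqcup_bg_bJ_jW$ with $g_b\in\GL(R_0)$.
Fix a compact open subgroup $U_0\subset U$ normalized by $\GL(R_0)$.
Define $\xi_b$, supported on $U_0g_bJ_jW$, by
\[
\xi_b(ug_byW)=\theta(y),\qquad u\in U_0,\ y\in J_j.
\]
It is an eigenvector of $J_j$, for a conjugate $\theta_b$ of $\theta^{-1}$.
Let $\sH_b\subset\sH^-$ consist of the $\theta_b$-eigenvectors which are fixed by the stabilizer of $\xi_b$.
It is a $\Gal_F$-stable subspace of finite dimension, independent of $I$.
The $\sH^-$-component of $\AJ_t(Y_I(\xi_b))$ has coefficients in $\sH_b$.

By the claim and the definition of $\sH^-$, the image of $\sH_b$ in the Jacquet module $(\sH^-)_U$ is zero.
Thus $\sum_{u\in U_1/U_0}u$ kills every $\sH_b$, if $U_1\supset U_0$ is a sufficiently large compact open subgroup normalized by $\GL(R_0)$.
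The set $\Omega_v=U_1\Xi$ and the function
\[
\xi=\sum_{u\in U_1/U_0}\sum_bu\,\xi_b
\]
have the required properties, since the summands have disjoint supports by \eqref{open}.
\end{proof}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem \ref{main}]
Take $\Omega_v$ and $\xi$ from Proposition \ref{test}, and let $K_v$ be a level for $\Omega_v$.
Choose an open normal subgroup $K_v'\subset K_v$ which fixes $\xi$, such that $K'=K_v'K^v$ is neat.
Let $\Pi$ be the finite set of $\pi$ which occur in $(\sH^+)^{K_v'}$.
Assertion (1) is Proposition \ref{good}.

Let $L=F(\sqrt{a_I})$, which is totally real.
By Proposition \ref{key} and Corollary \ref{crit}, the class $\AJ_t(Y_I(\xi))$ is nonzero in $H^1(L,\sH(n))$.
By Proposition \ref{test} and \eqref{rec}, it lies in the $\eta_I$-eigenspace of $H^1(L,\sH^+(n))$, which is $H^1(F,\sH^+(n)\otimes\eta_I)$.

The eigenvalues of $t$ are units on $\sH_{K'}$ and nonunits on $H^{2n}(\oX_{K'},\Qt)$.
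So there is a polynomial $P$ such that $P(t)$ is the identity on the former and zero on the latter.
Then $Y_I=P(t)Y_I(\xi)$ is a homologically trivial special cycle which satisfies (2).

By Corollary \ref{alg}, each $Y_I$ is nonzero modulo algebraic equivalence.
These classes are eigenvectors of $\Gal_F$ for distinct characters, so (3) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The homologically trivial special cycles with rational coefficients span a $\Q$-subspace of the Griffiths group of $\oX_{K'}$.
By Theorem \ref{main} (3), it has infinite dimension after extension of scalars, and hence before.
The same holds for every smaller level, since pullback followed by pushforward is multiplication by the degree.

Taking closures, we see that the rational cycles modulo algebraic equivalence on a smooth projective compactification form a space of infinite dimension.
The homologically trivial classes have finite codimension in it.
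\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Apply Theorem \ref{main} to the sets $I=\{\fq\}$.
Since $\Pi$ is finite, a single $\pi\in\Pi$ satisfies (2) for a set of $\fq$ of positive upper density.
Letting $m$ tend to infinity in (1), we obtain infinitely many $\tau$, even up to quadratic twist.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $I=\{\fq\}$.
Compose $\AJ_t$ with the projection to the $\pi$-component and a suitable linear form.
This gives a linear form $\ell_0$ on $\CH^n(\oX_{K'})\otimes\C$, with the Hecke eigenvalues of $\tau$ at almost all primes, such that $\ell_0(Y_I(\xi))\neq0$.

After shrinking $K'$ at $\fq$ to a subgroup $K''$, the character $\eta_\fq\circ\nu$ defines a locally constant function $\varepsilon$ on $\oX_{K''}$.
Let $\mathrm{pr}$ be the projection to $\oX_{K'}$, and put $\ell(Z)=\ell_0(\mathrm{pr}_*(\varepsilon Z))$.
This linear form has the Hecke eigenvalues of $\tau\otimes\eta_\fq$, and it is nonzero on $\varepsilon\cdot\mathrm{pr}^*Y_I(\xi)$.
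By \eqref{equiv}, this cycle is attached to a left $H_{W_I}(\A_f)$-invariant function.
It is therefore a combination of cycles $Z(T,\phi)$, and $\ell(Z(T,\phi))\neq0$ for one of them.
By \cite{zha,br}, the image of Kudla's generating series under any linear form is a Siegel modular form of degree $n$ and weight $\frac12\dim V=n+\frac12$.
\end{proof}

\end{document}
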